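\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb, amsthm, amsmath, amsfonts}
\usepackage{hyperref}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\overline{\mathbb{C}P^2}}
\DeclareMathOperator{\inte}{int}

\title{Exotic $\mathbb{R}^4$'s that embed in no compact $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are exotic $\R^4$'s that do not smoothly embed in any compact $4$-manifold. The universal $\R^4$ of Freedman and Taylor is one of them. This follows from a sharp finiteness theorem: we construct an exotic $\R^4$ of which a compact $4$-manifold $M$ can contain at most $\dim H_2(M;\Z_2)$ disjoint copies. We also show that every compact subset of an exotic $\R^4$ embeds in a definite $4$-manifold bounded by a homology sphere. As a consequence, the universal $\R^4$ is not an end-sum of copies of finitely many shaved $\R^4$'s, which rules out two descriptions suggested by Bennett.
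\end{abstract}

\maketitle

\section{Introduction}

The size of an exotic $\R^4$ is traditionally measured by the closed $4$-manifolds that fail to contain it. The first examples, which came from the theorems of Freedman \cite{F} and Donaldson \cite{Do}, were recognized as exotic because they do not embed in $S^4$. Yet they were constructed inside $\CP$ or a connected sum of copies of $S^2\times S^2$ (see \cite{G0}). At the other extreme lies the \textit{universal $\R^4$} of Freedman and Taylor \cite{FT}, denoted $U$, which contains every exotic $\R^4$. It is natural to ask whether compact manifolds are large enough to hold all of these examples. Is every exotic $\R^4$ diffeomorphic to an open subset of a compact $4$-manifold? Equivalently, is $U$?

The known obstructions all require something of the ambient manifold. Donaldson's theorem and its extension by Taubes \cite{Tau} apply when it is definite, and they underlie the infinite families of \cite{G1} and \cite{Tau}. Furuta's $10/8$ inequality \cite{Fu2} applies when it is spin. Bi\v{z}aca and Etnyre \cite{BE} used it to show that each closed spin $4$-manifold misses some exotic $\R^4$, and Taylor \cite{Tay} developed this into an invariant whose value on $U$ is infinite. However, Taylor's methods also give $\R^4$'s with infinite invariant inside $\CP$, so this invariant cannot answer the question. Bennett \cite{Be} brought in Stein surfaces, finding large $\R^4$'s that embed in them and others that are excluded by the adjunction inequality. None of these arguments applies to $\CP\#\CPb$, and to our knowledge it was not known whether this one manifold contains every exotic $\R^4$.

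We answer the question negatively. Compact manifolds are allowed to be nonorientable and to have boundary.

\begin{theorem}\label{A}
There is an open Stein surface containing uncountably many diffeomorphism types of exotic $\R^4$'s that do not smoothly embed in any compact $4$-manifold. The universal $\R^4$ does not smoothly embed in any compact $4$-manifold. In fact, for each compact $4$-manifold $M$, some compact, codimension-$0$ submanifold of $U$ does not smoothly embed in $M$.
\end{theorem}

\noindent This is contained in Theorem \ref{nocompact}. There is a parallel in dimension three, where Haken \cite{H} used his finiteness theorem for incompressible surfaces to show that the contractible open manifold studied by Kister and McMillan \cite{KM} embeds in no compact $3$-manifold. Theorem \ref{A} also comes from a finiteness theorem, although the objects being counted are now topologically trivial.

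\begin{theorem}\label{B}
There is an exotic $\R^4$, denoted $R$, such that every compact $4$-manifold $M$ contains at most $\dim H_2(M;\Z_2)$ pairwise disjoint open subsets diffeomorphic to $R$. This number is attained whenever $M$ is a connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$.
\end{theorem}

\noindent For example, $R$ embeds in $\CP$, but any two copies of it in $\CP$ intersect. Theorem \ref{packing} and Corollary \ref{sharp} give finer statements, in which the two orientations of $R$ detect $b^-$ and $b^+$ separately.

Since $U$ does not fit inside one compact manifold, one may hope to build it by repeating a single compact piece infinitely often. Bennett suggested two descriptions of this kind. The first is $L_\infty\natural\overline{L_\infty}$, where $L_\infty$ is the infinite end-sum of one of her large $\R^4$'s \cite[end of Section 3]{Be}. The second is $\natural_\infty E$, where $E$ is a sufficiently large term in an exhaustion of $U$ \cite[Example 4.4]{Be}. Neither the Taylor invariant nor embeddings in closed definite manifolds distinguish these from $U$. We show that no such description exists.

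\begin{theorem}\label{C}
Suppose that each of $E_1,\ldots,E_s$ is an $\R^4$ that embeds with compact closure in another $\R^4$. Then $U$ does not smoothly embed in any finite or infinite end-sum of copies of $E_1,\ldots,E_s$ with arbitrary orientations. In particular, neither $L_\infty\natural\overline{L_\infty}$ nor $\natural_\infty E$ is diffeomorphic to $U$.
\end{theorem}

\noindent See Theorem \ref{notfg} and Corollary \ref{candidates}. Its proof has to deal with arbitrary summands $E_i$, whose compact subsets may embed in no closed definite manifold. The next result shows that this difficulty disappears once a homology sphere is allowed as boundary.

\begin{theorem}\label{D}
Every compact, codimension-$0$ submanifold of an oriented exotic $\R^4$ admits an orientation-preserving embedding in a compact, simply connected, definite $4$-manifold bounded by a homology sphere. The sign of the intersection form can be prescribed.
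\end{theorem}

Both obstructions come from one sequence of exotic $\R^4$'s, denoted $R_n$ for even $n\geq 2$. A copy of $R_n$ in a $4$-manifold allows us to add the Brieskorn sphere $\Sigma(2,3,6n-1)$ to its boundary, without changing the intersection form. The construction is a version with boundary of the classical cut-and-paste argument of \cite{G0} and \cite[Example 5.10]{Tay}. Its position inside a Stein domain follows \cite[Theorem 3.4]{Be}. We then quote two results from instanton theory. Fr{\o}yshov's invariant $q_3$, through the recent inequality of Daemi, Liu and Miller Eismeier \cite{DLM}, limits the number of Brieskorn spheres that can be added. The invariant $r_0$ of Nozaki, Sato and Taniguchi \cite{NST}, which refines arguments of Fintushel--Stern \cite{FS} and Furuta \cite{Fu1}, limits the size of $n$. Theorems \ref{A} and \ref{B} rely on the preprint \cite{DLM}, while Theorems \ref{C} and \ref{D} do not.

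\vspace{1em}
\textbf{Organization:} Section 2 proves Theorem \ref{D}. Section 3 constructs the manifolds $R_n$ and counts their copies in compact manifolds. Section 4 combines the two to study infinite end-sums.

\vspace{1em}
\textbf{Conventions:} ``An $\R^4$'' is a smooth manifold homeomorphic to $\R^4$. Manifolds and embeddings are smooth unless they are called topological, and embeddings preserve orientation only when we say so. A bar or a minus sign reverses orientation. Homology has integer coefficients unless others are shown, and homology spheres are integral, oriented and $3$-dimensional. A cobordism $W$ from $Y$ to $Y'$ is compact, connected and oriented, with $\partial W=-Y\sqcup Y'$. Blowing up means taking a connected sum with $\CPb$. The form of rank zero counts as definite of both signs. Handlebodies are locally finite. References to \cite{Be} use the numbering of its arXiv version.

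\section{Surrounding compact sets by homology spheres}

In high dimensions, a hypersurface near a simply connected end can be simplified by trading handles between its two sides, as in Browder--Levine--Livesay \cite{BLL} and Siebenmann \cite{Si}. In dimension four this meets two problems. The disks that we want to trade have double points, and removing a disk from one side may enlarge the fundamental group of that side. Blowing up solves both problems, and it keeps the intersection form definite.

\begin{lemma}\label{disks}
Let $Q$ be a connected, oriented $4$-manifold, and let $\gamma_1\cup\cdots\cup\gamma_r$ be a link in $\partial Q$ whose components are nullhomotopic in $Q$. Then there is a blow-up $Q^\#$ of $Q$ at finitely many interior points in which the $\gamma_i$ bound disjoint, properly embedded disks with the following property. If $Q'$ is the complement of open tubular neighborhoods of these disks, then inclusion induces an isomorphism $\pi_1(Q')\to\pi_1(Q^\#)\cong\pi_1(Q)$.
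\end{lemma}

\begin{proof}
Start with generically immersed disks. Near a double point of their union, of either sign, there is an orientation-preserving chart in which the two unoriented sheets are the coordinate axes of $\mathbb{C}^2$. Blowing up the origin separates the sheets. After doing this at all double points, the disks are embedded and disjoint. Now blow up one more point on each disk. The new exceptional sphere meets that disk transversely in one point and misses the others, so a meridian of each disk is nullhomotopic in $Q'$. The map $\pi_1(Q')\to\pi_1(Q^\#)$ is onto and its kernel is normally generated by these meridians. Hence it is an isomorphism.
\end{proof}

Suppose that $Q$ is glued to a $4$-manifold $P$ along a closed, connected $3$-manifold containing the link. We can apply the lemma and move the tubular neighborhoods of the disks from $Q^\#$ to $P$. We call this \textit{trading the link from $Q$ to $P$}. It attaches $2$-handles to $P$ along the $\gamma_i$ and leaves the fundamental group of the other side unchanged. The common boundary changes by Dehn surgery, so it remains connected.

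\begin{theorem}\label{definite}
Let $K$ be a compact, codimension-$0$ submanifold of an oriented $\R^4$, denoted $E$. Then $K$ has an orientation-preserving embedding in the interior of a compact, simply connected $4$-manifold $W$ such that $\partial W$ is a homology sphere and the intersection form of $W$ is $m\langle-1\rangle$ for some $m\geq0$. The same holds with $\langle 1\rangle$ in place of $\langle-1\rangle$.
\end{theorem}

\begin{proof}
The last sentence follows by applying the first statement to $\overline{E}$ and reversing orientations.

Every compact subset of $E$ lies in the interior of a compact, connected, codimension-$0$ submanifold with connected complement. Indeed, $E$ has one end, so we may take any connected submanifold containing the subset in its interior and fill in its bounded complementary components. The boundary is then connected, because $H_1(E)=0$. Choose such a submanifold $A_0$ around $K$. Using a homeomorphism with $\R^4$, choose a round topological ball $D$ around $A_0$. Then choose another such submanifold $A$ around $D$. Put
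\[Y=\partial A,\qquad B=E-\inte A,\qquad Z=A-\inte A_0.\]
All three are connected. We have $B\subseteq E-D\subseteq Z\cup B$ and $E-D$ is simply connected. Therefore
\begin{equation}\label{null}
\pi_1(B)\to\pi_1(Z\cup B)\quad\text{is trivial.}
\end{equation}
We will modify this decomposition several times, away from $A_0$, keeping the letters $A$, $B$, $Y$ and $Z$. The ambient manifold $M=A\cup B$ will always be a blow-up of $E$. Its one-point compactification $\widehat M$ is a closed topological manifold, and $\widehat B=B\cup\{\infty\}$ is a compact topological manifold with boundary $Y$. In particular, $\pi_1(B)\cong\pi_1(\widehat B)$ is finitely presented.

First we arrange that $\pi_1(Y)\to\pi_1(B)$ is onto. Represent generators of $\pi_1(B)$ by disjoint, properly embedded arcs with endpoints in a small ball in $Y$. Move tubular neighborhoods of these arcs from $B$ to $Z$. The arcs have codimension $3$, so $\pi_1(B)$ is unchanged and \eqref{null} still holds. Each generator is now represented in $Y$.

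Next we arrange that every loop in $Y$ is nullhomotopic in $Z$. Since $\pi_1(Y)$ is finitely generated and $\pi_1(B)$ is finitely presented, the kernel of $\pi_1(Y)\to\pi_1(B)$ is normally generated by the components $\gamma_1,\ldots,\gamma_r$ of a link. By the Seifert--van Kampen Theorem,
\[\pi_1(Z\cup B)\cong\pi_1(Z)/\langle\langle\gamma_1,\ldots,\gamma_r\rangle\rangle.\]
Trade this link from $B$ to $Z$. The right side is the fundamental group of the new $Z$, so $\pi_1(Z)\to\pi_1(Z\cup B)$ is now an isomorphism. The new $B$ lies in a blow-up of the old one, so \eqref{null} persists. Thus every loop in the new $Y\subseteq B$ is nullhomotopic in $Z\cup B$, and hence in $Z$. Moreover, $\pi_1(Y)\to\pi_1(B)$ is still onto. This is because loops in the old $Y$ can be pushed off a neighborhood of the link, and the trade did not change $\pi_1(B)$.

Now choose a link in $Y$ that normally generates $\pi_1(Y)$, and trade it from $Z$ to $B$. This makes $B$ simply connected. Since $M$ is also simply connected, the Seifert--van Kampen Theorem shows that $\pi_1(A)$ is normally generated by the image of the new $\pi_1(Y)$. Choose a link that normally generates this new $\pi_1(Y)$, and trade it from $B$ to $A$. This makes $A$ simply connected, and $B$ remains simply connected.

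It remains to make the intersection form unimodular. Let $m$ be the total number of blow-ups, so that $\widehat M$ has intersection form $m\langle-1\rangle$. Excision and duality give
\[H_3(\widehat M,A)\cong H^1(\widehat B)=0,\qquad H_2(\widehat M,A)\cong H^2(\widehat B),\]
and the last group is torsion-free because $H_1(\widehat B)=0$. So $H_2(A)$ injects as a direct summand of $H_2(\widehat M)$. Extend a basis $e_1,\ldots,e_k$ of $H_2(A)$ to a basis $e_1,\ldots,e_m$ of $H_2(\widehat M)$.

Since $H_2(A,Y)\cong\operatorname{Hom}(H_2(A),\Z)$, for each $i>k$ there is a relative $2$-cycle $c_i$ in $A$ with $c_i\cdot x=e_i\cdot x$ for all $x\in H_2(A)$. We can assume that the boundaries of the $c_i$ are disjoint knots $\kappa_i\subseteq Y$. Form $W$ by attaching $2$-handles to $A$ along these knots. This is done abstractly, not inside $M$. Capping off $c_i$ with the core of its handle gives a class $f_i$, and $e_1,\ldots,e_k,f_{k+1},\ldots,f_m$ is a basis of $H_2(W)$. For $i\neq j$, we can band $\kappa_i$ to a meridian of $\kappa_j$ and add the band and the meridional disk to $c_i$. This changes $f_i\cdot f_j$ by $1$ or $-1$, as we choose, and changes no other off-diagonal entry of the intersection matrix. So we can arrange that $f_i\cdot f_j=e_i\cdot e_j$ for all $i\neq j$. Finally, choose the framings so that $f_i\cdot f_i=e_i\cdot e_i$.

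The resulting $W$ is simply connected, has intersection form $m\langle-1\rangle$, and contains $K\subseteq A_0$ in its interior. Its boundary is connected, and is a homology sphere because the form is unimodular.
\end{proof}

\section{Large $\R^4$'s in compact $4$-manifolds}

We first collect the facts that we need about Casson handles and end-sums. Expositions can be found in \cite[Chapter 9]{GS} and \cite[Sections 2 and 3]{Be}.

We use Casson's Embedding Theorem \cite{C} for a single disk. Let $D$ be an immersed disk in a simply connected $4$-manifold $Z$, with $\partial D$ embedded in $\partial Z$. Suppose that some $\beta\in H_2(Z)$ has $D\cdot\beta=1$ and $\beta\cdot\beta$ even. Then $D$ is homotopic rel boundary to the first stage disk of a Casson handle in $Z$. This Casson handle is attached to $\partial D$ with the framing for which the homological self-intersection number of $D$ is zero. Every Casson handle has an orientation-preserving embedding in the standard $2$-handle, and by \cite{F} it is homeomorphic to the standard open $2$-handle. Both maps respect the framed attaching region.

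We write $\natural$ for the end-sum of oriented $\R^4$'s. It is well defined for finite and countable collections \cite[Appendix]{G1}, and it contains its summands as disjoint open subsets. An $\R^4$ in a $4$-manifold is \textit{shaved} if it is the interior of a flat topological $4$-ball whose boundary is smooth near some point. An end-sum of shaved $\R^4$'s embeds in the corresponding end-sum or connected sum of the ambient manifolds (see \cite{G1} and the discussion following \cite[Definition 3.3]{Be}).

Let $J$ be the left-handed trefoil. For $n\geq1$, put
\[\Sigma_n=S^3_{-1/n}(J)=\Sigma(2,3,6n-1).\]
Thus $\Sigma_1$ is the Poincar\'e sphere, oriented as the link of a singularity. Let $S$ be the result of attaching a $0$-framed $2$-handle to $B^4$ along the right-handed trefoil. This knot has a Legendrian representative with Thurston--Bennequin number $1$, so $S$ is a Stein domain \cite{G2}.

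\begin{theorem}\label{construction}
For every even $n\geq2$ there is an oriented $\R^4$, denoted $R_n$, containing a compact topological $4$-ball $K_n$, with the following properties.
\begin{enumerate}
\item $R_n$ has shaved, orientation-preserving embeddings in $\inte S$ and in $\CPb$.
\item Suppose that $M$ is a compact, connected, oriented $4$-manifold, and that $\inte K_{n_1},\ldots,\inte K_{n_j}$ have orientation-preserving embeddings in $M$ with disjoint images. Then there is a compact, connected, oriented $4$-manifold $M'$ with
\[\partial M'=\partial M\sqcup\Sigma_{n_1}\sqcup\cdots\sqcup\Sigma_{n_j}\]
that has the same first homology and the same intersection form as $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
The knot $J$ bounds an immersed disk in $B^4$ with a single double point, which is negative. Blowing up this point gives an embedded disk in $B^4\#\CPb$. It meets the exceptional sphere in two points of opposite sign, so it is nullhomologous. Let $N$ be its exterior. Then $\partial N=S^3_0(J)$, the group $H_1(N)\cong\Z$ is generated by a meridian $\mu$ of $J$, $H_2(N)\cong\Z$, and $H_3(N)=0$. Attaching a $0$-framed $2$-handle $h_0$ to $N$ along $\mu$ restores $B^4\#\CPb$, and adding a $4$-ball gives $\CPb$. The union of this $4$-ball with $h_0$ is the $0$-trace of the mirror of $J$. Thus
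\[\CPb=N\cup S.\]

Now attach a $2$-handle to $\mu$ with framing $n$ instead. More precisely, let $Z_n$ be obtained from $[0,1]\times\partial N$ by attaching an $n$-framed $2$-handle along $\{1\}\times\mu$, and glue it to $N$ along $\{0\}\times\partial N$ to form $V_n$. A slam-dunk identifies $\partial V_n$ with $S^3_{-1/n}(J)=\Sigma_n$. We have $H_1(V_n)=H_3(V_n)=0$ and $H_2(V_n)\cong\Z$.

We claim that $Z_n$ contains a Casson handle attached to $\{0\}\times\mu$ with framing $0$. The manifold $Z_n$ is simply connected, since $\mu$ normally generates $\pi_1(S^3_0(J))$. Let $D_0$ be the union of $[0,1]\times\mu$ with the core of the $2$-handle. Its self-intersection number relative to the $0$-framing is $n$. Let $\beta\in H_2(Z_n)$ be the class of a capped-off Seifert surface of $J$, oriented so that $D_0\cdot\beta=1$. Note that $\beta\cdot\beta=0$. The class $\beta$ is spherical and $n$ is even, so there is an immersed disk $D$ with boundary $\{0\}\times\mu$ in the class $[D_0]-\frac n2\beta$. It satisfies $D\cdot\beta=1$, and its self-intersection number relative to the $0$-framing is $n-2\cdot\frac n2=0$. Casson's theorem now provides the required Casson handle $CH$.

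Let $\Omega\subseteq V_n$ be the interior of $N\cup CH$. Embedding $CH$ in $h_0$ gives an orientation-preserving embedding $i:\Omega\to\CPb$ that is the identity on $\inte N$. By Freedman's theorem, $\Omega$ is homeomorphic to the interior of $N\cup h_0$, which is $\CPb$ minus a point. So the end of $\Omega$ has a proper topological collar $c:S^3\times[-1,\infty)\to\Omega$. Let $N'$ be the complement in $N$ of an open collar of $\partial N$. Since $N'$ is compact, we can choose $c$ to miss it. By \cite[Theorem 8.1A]{FQ}, we can also assume that $c$ is smooth near a line $\{p\}\times(-1,\infty)$. For $t\geq0$, put
\[C_t=\Omega-c\big(S^3\times(t,\infty)\big),\qquad B_t=\CPb-i(\inte C_t).\]
Each $C_t$ is homeomorphic to $\CPb$ minus an open ball, and $B_t$ is a compact topological manifold with bicollared boundary $S^3$. The Seifert--van Kampen Theorem and the Mayer--Vietoris sequence show that $B_t$ is contractible. Hence it is a flat topological $4$-ball by \cite{F}. These balls shrink as $t$ increases. Define
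\[R_n=\inte B_0,\qquad K_n=B_1,\]
with the smooth structure and orientation that $R_n$ inherits from $\CPb$. The ball $B_0$ lies in $\CPb-N'$, which is diffeomorphic to $\inte S$, and its boundary is smooth near $i(c(p,0))$. This proves (1).

For (2), suppose that $f:\inte K_n\to M$ is an orientation-preserving embedding. Let
\[M'=\big(M-f(\inte B_2)\big)\cup\big(V_n-\inte C_2\big),\]
where $\partial C_2$ is identified with $f(\partial B_2)$ by $f\circ i$. A neighborhood of the gluing sphere is identified with the open subset $c(S^3\times(1,3))$ of $\Omega$, using $f\circ i$ for $t\leq2$ and the inclusion in $V_n$ for $t\geq2$. Both maps are smooth and preserve orientation. So the smooth structures and orientations of $M$, $\Omega$ and $V_n$ fit together on $M'$, and $\partial M'=\partial M\sqcup\Sigma_n$.

Let $\Delta_n$ be the topological manifold obtained from $V_n-\inte C_2$ by capping off the $3$-sphere with a ball. Topologically, $V_n=\Delta_n\#\CPb$ and $M'=M\#\Delta_n$. Our computation of $H_*(V_n)$ shows that $\Delta_n$ is acyclic. So $M'$ has the same first homology and intersection form as $M$. The modification takes place inside the image of $f$, so it can be performed on several disjoint images at once.
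\end{proof}

To use property (2), we need an invariant of homology spheres that is constrained by indefinite cobordisms with odd forms. Such an invariant comes from Fr{\o}yshov's work on instanton homology with $\Z_2$ coefficients \cite{Fr}.

\begin{theorem}[Daemi--Liu--Miller Eismeier \cite{DLM}]\label{q3}
Fr{\o}yshov's integer-valued invariant $q_3$ of homology spheres has the following properties.
\begin{enumerate}
\item If $W$ is a cobordism from $Y$ to $Y'$ with $H_1(W;\Z_2)=0$, then
\[-b^+(W)\leq q_3(Y')-q_3(Y)\leq b^-(W).\]
\item The connected sum of $j\geq0$ copies of $\Sigma(2,3,5)$ has $q_3=j$.
\end{enumerate}
\end{theorem}

\noindent Part (1) is the main inequality of \cite{DLM}, and connected sums with the Poincar\'e sphere are treated in Section 2.3 of that paper. See also \cite[Section 2]{GM} for a summary of the definition and of (1).

For a closed, oriented $4$-manifold $X$, let $\tau(X)$ be the minimal number of generators of the $2$-primary torsion subgroup of $H_1(X)$. Duality and the Universal Coefficient Theorem give
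\begin{equation}\label{betti}
\dim H_2(X;\Z_2)=b^+(X)+b^-(X)+2\tau(X).
\end{equation}
A \textit{core} in a $4$-manifold will mean the image of an embedding of $\inte K_n$ for some even $n\geq2$. In an oriented manifold, we call it \textit{positive} or \textit{negative} according to whether the embedding preserves or reverses orientation. Different cores may use different values of $n$.

\begin{theorem}\label{packing}
Cores satisfy the following bounds.
\begin{enumerate}
\item A closed, connected, oriented $4$-manifold $X$ contains at most $b^-(X)+\tau(X)$ disjoint positive cores and at most $b^+(X)+\tau(X)$ disjoint negative cores.
\item A compact $4$-manifold $M$ contains at most $\dim H_2(M;\Z_2)$ disjoint cores.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that $X$ contains $j\geq1$ disjoint positive cores, with indices $n_1,\ldots,n_j$. Put $Y=\Sigma_{n_1}\#\cdots\#\Sigma_{n_j}$. We will estimate $q_3(Y)$ from both sides.

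The manifold $\Sigma_n$ is obtained by $-1$-surgery on each of $n$ parallel copies of $J$ with pairwise linking number zero. Attaching $2$-handles along the last $n-1$ copies therefore gives a cobordism from $\Sigma_1$ to $\Sigma_n$, with $H_1=0$ and intersection form $(n-1)\langle-1\rangle$. Doing this in each summand gives a cobordism from $\#j\Sigma_1$ to $Y$ with $H_1=0$ and $b^+=0$. By Theorem \ref{q3},
\[q_3(Y)\geq q_3(\#j\Sigma_1)=j.\]

For the upper bound, apply Theorem \ref{construction}(2) to $X$. From the result, remove an open ball and open tubular neighborhoods of $j-1$ arcs joining the $j$ boundary components. This produces a cobordism $W$ from $S^3$ to $Y$, with the same first homology and intersection form as $X$. Write $H_1(W)$ as the sum of a free group of rank $b_1(X)$, a finite $2$-group, and a group of odd order. Perform surgery on $b_1(X)+\tau(X)$ disjoint circles that generate the first two summands. The new cobordism $W'$ has $H_1(W';\Z_2)=0$. Each surgery preserves the signature and increases the Euler characteristic by $2$. A cobordism between homology spheres has nondegenerate intersection form and Euler characteristic $b_2-2b_1$. It follows that $b_2(W')=b_2(X)+2\tau(X)$, and so $b^-(W')=b^-(X)+\tau(X)$. By Theorem \ref{q3},
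\[q_3(Y)\leq b^-(X)+\tau(X).\]
This proves the first bound in (1). The second follows by reversing the orientation of $X$.

For (2) we may assume that $M$ is connected. If $M$ is closed and orientable, add the two bounds from (1) and use \eqref{betti}. If $M$ is orientable with nonempty boundary, then $j$ disjoint cores in $M$ give $2j$ disjoint cores in its double $DM$. The exact sequence
\[H_2(M;\Z_2)\to H_2(DM;\Z_2)\to H_2(M,\partial M;\Z_2)\cong H^2(M;\Z_2)\]
shows that $2j\leq\dim H_2(DM;\Z_2)\leq2\dim H_2(M;\Z_2)$. Finally, suppose that $M$ is nonorientable. Cores are simply connected, so $j$ disjoint cores lift to $2j$ disjoint cores in the orientation double cover $\widetilde M$. The transfer sequence
\[H_2(M;\Z_2)\to H_2(\widetilde M;\Z_2)\to H_2(M;\Z_2)\]
is exact, so $2j\leq\dim H_2(\widetilde M;\Z_2)\leq2\dim H_2(M;\Z_2)$.
\end{proof}

These bounds cannot be improved. Put $R=R_2$ and $R_{a,b}=(\natural_a\overline R)\natural(\natural_bR)$ for integers $a,b\geq0$.

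\begin{cor}\label{sharp}
Let $X$ be a connected sum of copies of $\CP$, $\CPb$ and $S^2\times S^2$. Then $R_{a,b}$ has an orientation-preserving embedding in $X$ if and only if $a\leq b^+(X)$ and $b\leq b^-(X)$. In particular, $X$ contains $b_2(X)$ disjoint copies of $R$.
\end{cor}

\begin{proof}
The inequalities are necessary by Theorem \ref{packing}(1). Conversely, Theorem \ref{construction}(1) gives a shaved copy of $R$ in $\CPb$, and therefore one of $\overline R$ in $\CP$. The double $S\cup\overline S$ is $S^2\times S^2$, because $S$ is obtained from $B^4$ by attaching a single $2$-handle with even framing. This double contains the boundary sum of $S$ and $\overline S$, so it contains a shaved copy of $R\natural\overline R$. Summing these shows that $R_{b^+(X),\,b^-(X)}$ embeds in $X$, and this manifold contains $R_{a,b}$ whenever the inequalities hold.
\end{proof}

Every copy of $R$ contains a core, so Theorem \ref{B} follows from Theorem \ref{packing}(2) and Corollary \ref{sharp}. We now pass to the infinite end-sum
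\[R_\infty=R_2\natural R_4\natural R_6\natural\cdots.\]

\begin{theorem}\label{nocompact}
Let $E$ be any $\R^4$ containing $R_\infty$, such as $R_\infty$ itself or $U$.
\begin{enumerate}
\item For every compact $4$-manifold $M$, some compact, codimension-$0$ submanifold of $E$ does not embed in $M$.
\item If $H$ is a $4$-dimensional handlebody with finitely many $3$-handles and $\dim H_2(H;\Z_2)<\infty$, then $E$ does not embed in the interior of $H$.
\end{enumerate}
Furthermore, there is an open Stein surface containing uncountably many diffeomorphism types of $\R^4$'s that each contain $R_\infty$.
\end{theorem}

\begin{proof}
The balls $K_2,K_4,\ldots$ are disjoint compact subsets of $E$. For (1), take a compact submanifold containing more than $\dim H_2(M;\Z_2)$ of them in its interior. It does not embed in $M$, by Theorem \ref{packing}(2).

For (2), suppose that $E$ embeds in $\inte H$. Any $j$ of these balls lie in the interior of a finite subhandlebody $H'$, which we can choose to contain all the $3$-handles. Then $H_3(H,H';\Z_2)=0$, so $H_2(H';\Z_2)$ injects into $H_2(H;\Z_2)$. Theorem \ref{packing}(2) gives $j\leq\dim H_2(H;\Z_2)$. This is a contradiction for large $j$.

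Each $R_n$ is shaved in $\inte S$. So $R_\infty$ embeds in the end-sum of the standard $\R^4$ with infinitely many copies of $\inte S$. This is an open Stein surface by \cite{G2} (compare \cite[Theorem 3.4]{Be}). Each $R_n$ is also shaved in $\CPb$. So every compact, codimension-$0$ submanifold of $R_\infty$ has an orientation-preserving embedding in a closed, simply connected, negative definite $4$-manifold. For an open $4$-manifold with this property, \cite[Theorem 7.1]{G3} and its proof give uncountably many nondiffeomorphic smoothings, each of which both embeds in the original manifold and contains a copy of it. (The result is used in this form in the proof of \cite[Theorem 4.17]{Be}.) Applying this to $R_\infty$ proves the last claim.
\end{proof}

This completes the proof of Theorem \ref{A}. Part (2) shows that every Stein surface containing $R_\infty$ has infinite-dimensional second homology with $\Z_2$ coefficients. The conclusion of part (1) also passes to arbitrary open manifolds.

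\begin{cor}
Every connected, open, topological $4$-manifold has a smoothing that does not embed in any compact $4$-manifold.
\end{cor}

\begin{proof}
There is at least one smoothing by \cite{Q}. Orient a tubular neighborhood of a proper ray, and end-sum with $R_\infty$ along this ray. The homeomorphism type does not change, and the new smoothing contains $R_\infty$.
\end{proof}

\section{Infinite end-sums and the universal $\R^4$}

Counting cores does not distinguish $U$ from an infinite end-sum such as $\natural_\infty(R\natural\overline R)$, since both contain infinitely many of each sign. In this section we ask instead which indices $n$ can occur. We use the following properties of the invariant $r_0$. They are the case $s=0$ of Theorem 1.1 of \cite{NST}, together with the computation for Seifert homology spheres in Section 1.1 of that paper.

\begin{theorem}[Nozaki--Sato--Taniguchi \cite{NST}]\label{r0}
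Each homology sphere $Y$ has an invariant $r_0(Y)\in(0,\infty]$ with the following properties.
\begin{enumerate}
\item If there is a negative definite cobordism $W$ from $Y$ to $Y'$ with $H_1(W)=0$, then $r_0(Y)\leq r_0(Y')$.
\item $r_0(Y\#Y')\geq\min\{r_0(Y),r_0(Y')\}$.
\item $r_0(-\Sigma_n)=\dfrac{1}{24(6n-1)}$ for every $n\geq1$.
\end{enumerate}
\end{theorem}

Theorem \ref{definite} lets us transfer this invariant to exotic $\R^4$'s. The definition is modeled on that of the Taylor invariant, with definite manifolds bounded by homology spheres in place of closed spin manifolds.

\begin{definition}
Let $E$ be an oriented $\R^4$. For a compact, codimension-$0$ submanifold $K\subseteq E$, let $\mathcal W(K)$ be the collection of compact, simply connected, positive definite $4$-manifolds $W$ such that $\partial W$ is a homology sphere and $K$ has an orientation-preserving embedding in $\inte W$. Define
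\[\rho(E)=\inf_K\ \sup_{W\in\mathcal W(K)}r_0(\partial W)\in[0,\infty].\]
We call $E$ \textit{bounded} if it embeds with compact closure in another $\R^4$.
\end{definition}

\noindent Each $\mathcal W(K)$ is nonempty by Theorem \ref{definite}. Every shaved $\R^4$ is bounded, since adding an open exterior collar to a flat ball produces a larger $\R^4$.

\begin{lemma}\label{rho}
The invariant $\rho$ has the following properties.
\begin{enumerate}
\item If $E$ has an orientation-preserving embedding in $E'$, then $\rho(E)\geq\rho(E')$.
\item If $E$ is bounded, then $\rho(E)>0$.
\item For every finite or countable collection of oriented $\R^4$'s, $\rho(\natural_iE_i)=\inf_i\rho(E_i)$.
\item $0<\rho(R_n)\leq\dfrac1{24(6n-1)}$ for every even $n\geq 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (1) holds because every compact submanifold of $E$ is also one of $E'$.

For (2), suppose that $E$ has compact closure in $E'$, and orient $E'$ compatibly. Choose a compact, codimension-$0$ submanifold $K'\subseteq E'$ containing $E$, and use Theorem \ref{definite} to choose $W\in\mathcal W(K')$. This one manifold belongs to $\mathcal W(K)$ for every $K\subseteq E$. Hence $\rho(E)\geq r_0(\partial W)>0$.

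In (3), the inequality $\rho(\natural_iE_i)\leq\inf_i\rho(E_i)$ follows from (1). For the reverse inequality, fix a real number $r<\inf_i\rho(E_i)$ and a compact submanifold $K$ of the end-sum. Then $K$ lies in a finite boundary sum $A$ of compact, connected submanifolds $A_i\subseteq E_i$ with connected boundaries. These are obtained by taking large submanifolds that meet the tubes around the end-sum rays in initial segments, and joining them along the tubes. Choose $W_i\in\mathcal W(A_i)$ with $r_0(\partial W_i)>r$. Since $\partial A_i$ is connected, so is $W_i-\inte A_i$. It therefore contains an arc from $\partial A_i$ to $\partial W_i$. Using these arcs, we can embed $A$ in the interior of the boundary sum $W$ of the $W_i$, preserving orientation. Thus $W\in\mathcal W(K)$, and $r_0(\partial W)>r$ by Theorem \ref{r0}(2). This shows that $\rho(\natural_iE_i)\geq r$.

The lower bound in (4) follows from (2), because $R_n$ is shaved. For the upper bound, choose a compact, codimension-$0$ submanifold $K\subseteq R_n$ containing $K_n$, and let $W\in\mathcal W(K)$. Theorem \ref{construction}(2) produces a positive definite manifold $W'$ with $H_1(W')=0$ and $\partial W'=\partial W\sqcup\Sigma_n$. Then $\overline{W'}$ is a negative definite cobordism from $\partial W$ to $-\Sigma_n$. By Theorem \ref{r0},
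\[r_0(\partial W)\leq r_0(-\Sigma_n)=\frac1{24(6n-1)}.\]
This holds for every $W\in\mathcal W(K)$, which proves (4).
\end{proof}

In particular, $\rho(R_\infty)=\rho(U)=0$. On the other hand, repeating a summand does not decrease $\rho$.

\begin{theorem}\label{notfg}
Let $E_1,\ldots,E_s$ be bounded $\R^4$'s, and let $T$ be a finite or infinite end-sum of copies of these manifolds with arbitrary orientations. Then $R_n$ does not embed in $T$ for any sufficiently large even $n$. Consequently, neither $R_\infty$ nor $U$ embeds in $T$.
\end{theorem}

\begin{proof}
Let $\varepsilon$ be the minimum of the $2s$ numbers $\rho(E_i)$ and $\rho(\overline{E_i})$. By Lemma \ref{rho}(2) we have $\varepsilon>0$, and by Lemma \ref{rho}(3) both $\rho(T)$ and $\rho(\overline T)$ are at least $\varepsilon$. An embedding of $R_n$ in $T$ preserves orientation for one of the two orientations of $T$. By Lemma \ref{rho}(1) and (4), it forces
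\[\varepsilon\leq\rho(R_n)\leq\frac1{24(6n-1)}.\]
This fails for large $n$. The last claim follows because $R_\infty$ and $U$ contain every $R_n$.
\end{proof}

\noindent Every $R_n$ lies in the fixed Stein domain $S$, and hence in both $\CPb$ and $S^2\times S^2$. So such an end-sum $T$ always misses an $\R^4$ whose Taylor invariant is at most $1$.

\begin{cor}\label{candidates}
Let $L$ be any $\R^4$ from \cite[Theorem 3.4]{Be}, put $L_\infty=\natural_\infty L$, and let $E$ be any $\R^4$ from the exhaustion of $U$ in \cite[Theorem 3.7]{Be}. Then neither $L_\infty\natural\overline{L_\infty}$ nor $\natural_\infty E$ contains a copy of $U$. The same is true of their end-sum.
\end{cor}

\begin{proof}
The manifold $L$ is shaved in $\CPb$, and $E$ has compact closure in $U$. So both are bounded, and Theorem \ref{notfg} applies.
\end{proof}

This completes the proof of Theorem \ref{C}.

\begin{remark}
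Our results do not decide whether a large $\R^4$ can itself be Stein, a question raised in \cite{G2} and \cite{Be}. The proof of Theorem \ref{nocompact}(2) shows only that a Stein $\R^4$ cannot contain any of the manifolds $R_n$.
\end{remark}

\end{document}
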